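\documentclass[10pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb, enumerate, thmtools, stmaryrd}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=red]{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Proposition,numberlike=thm]{prop}
\declaretheorem[name=Lemma,numberlike=thm]{lemma}
\declaretheorem[name=Corollary,numberlike=thm]{cor}
\declaretheorem[name=Definition,style=definition,qed=$\blacktriangle$,numberlike=thm]{defn}
\declaretheorem[name=Remark,style=definition,qed=$\blacktriangle$,numberlike=thm]{rmk}

\newcommand{\w}{\wedge}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\br}[2]{\llbracket #1, #2 \rrbracket}
\newcommand{\bu}{\bullet}
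\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{A K\"ahler criterion for compact pluriclosed threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact complex threefold is K\"ahler if its complex structure is tamed by a symplectic form, or if it admits both a pluriclosed metric and a balanced metric. This settles the conjectures of Streets--Tian and of Fino--Vezzoni in complex dimension three. Both statements follow from a single criterion: a compact pluriclosed threefold is K\"ahler exactly when its Bott--Chern and Aeppli numbers agree in bidegree $(1,0)$. For surfaces, this is the classical condition that $b_1$ be even. K\"ahler identities with torsion supply a closed $(1,1)$-form in the Aeppli class of the metric, and a continuity argument for the Monge--Amp\`ere equation shows that this form can be taken to be positive.
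\end{abstract}

\tableofcontents

%%%%%%%%%%%%
\section{Introduction} \label{sec:intro}
%%%%%%%%%%%%

Two weakenings of the K\"ahler condition have been especially prominent in Hermitian geometry. A Hermitian metric $\omega$ on a complex $n$-fold is \emph{pluriclosed} if $\del\delbar\omega = 0$, and \emph{balanced} if $d\omega^{n-1} = 0$. Between the K\"ahler and the pluriclosed manifolds lie the \emph{Hermitian-symplectic} ones, which carry a closed real $2$-form with positive definite $(1,1)$-part. Equivalently, their complex structure is tamed by a symplectic form.

Streets--Tian~\cite{ST} and Li--Zhang~\cite{LZ} asked whether every compact Hermitian-symplectic manifold admits a K\"ahler metric. The affirmative statement is now called the Streets--Tian conjecture. A companion conjecture of Fino--Vezzoni~\cite{FV15, FV16} predicts that a compact complex manifold is K\"ahler as soon as it has a pluriclosed metric and a (possibly different) balanced metric. On surfaces, the second statement is trivial, and the first was proved in~\cite{LZ, ST} using the fact that a compact surface with even first Betti number is K\"ahler. Direct proofs of that fact are due to Buchdahl~\cite{Bu99} and Lamari~\cite{Lamari}.

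From dimension three onwards, the results known to us concern special families. Pluriclosed metrics have been excluded on non-K\"ahler manifolds in the Fujiki class by Chiose~\cite{Ch14}, on non-K\"ahler twistor spaces by Verbitsky~\cite{Ve14}, and on the connected sums of copies of $S^3 \times S^3$ arising from conifold transitions by Fu--Li--Yau~\cite{FLY}. Both conjectures hold for nilmanifolds with invariant complex structure~\cite{EFV, FV16, AN}. For a general Hermitian-symplectic threefold, Dinew--Popovici~\cite{DiP} introduced a functional on the Aeppli class of the metric whose critical points are the K\"ahler metrics, and they identified a cohomological obstruction to the existence of such points.

Here we prove both conjectures for all compact complex threefolds. More precisely, Theorem~\ref{thm:main} says that a compact pluriclosed threefold is K\"ahler if and only if every $\del\delbar$-closed $(1,0)$-form is closed up to a $\del$-exact term. If this holds, then the Aeppli class of every pluriclosed metric contains a K\"ahler form. If it fails, then the threefold is neither Hermitian-symplectic nor balanced, and it carries a nonzero closed positive $(1,1)$-current which is trivial in Aeppli cohomology.

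Our starting point is the method by which Albanese--Karigiannis--Mart\'in-Merch\'an--Milivojevi\'c~\cite{AKMM}, extending work of Verbitsky~\cite{Ve11}, obtained a Hodge decomposition on nearly K\"ahler manifolds. They feed K\"ahler identities with torsion into the graded Jacobi identity. The terms of the Laplacian which fail to preserve the bidegree then reassemble into the Laplacian of a second operator, so that harmonic forms satisfy additional first order equations. The same computation works for a pluriclosed metric, where it gives a version of identities due to Demailly~\cite{De86}, Bismut~\cite{Bismut}, and Cavalcanti~\cite{Cavalcanti}. We apply it to forms of type $(p,0)$ and count dimensions. Under the hypothesis above, the count removes the cohomological obstruction.

It then remains to prove positivity. For this we use the Hermitian Calabi--Yau theorem of Tosatti--Weinkove~\cite{TW}, together with techniques of Lamari~\cite{Lamari}, Demailly--P\u{a}un~\cite{DP}, Chiose~\cite{Ch16}, and Popovici~\cite{Popovici}. The familiar difficulty is that the Monge--Amp\`ere volume of a non-closed form is not cohomological (see~\cite{AGL}, for example). We get around it by showing that, in a pluriclosed threefold, the constant in a suitable Monge--Amp\`ere equation can never cross the value $1$.

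Section~\ref{sec:prelim} fixes notation and states the results that we quote. The identities are derived in Section~\ref{sec:id}, and their cohomological consequences in Section~\ref{sec:consequences}. Section~\ref{sec:positivity} treats positivity, and Section~\ref{sec:criterion} proves the criterion. In Section~\ref{sec:conclusion} we discuss the role of the dimension and raise some questions.

%%%%%%%%%%%%
\section{Preliminaries} \label{sec:prelim}
%%%%%%%%%%%%

Throughout, $M$ is a compact connected complex manifold of complex dimension $n$. Forms are smooth unless they are called currents. We write $\cA^{p,q}$ for the space of $(p,q)$-forms and $h^{p,q}$ for the Dolbeault numbers. A \emph{metric} is a positive definite real $(1,1)$-form.

%%%%%%
\subsection{Graded operators on Hermitian manifolds}
%%%%%%

For operators $A, B$ on forms, of degrees $|A|, |B|$, set $\br{A}{B} = AB - (-1)^{|A||B|}BA$. We have $\br{A}{B}^* = \br{B^*}{A^*}$ and the graded Jacobi identity
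$$ \br{A}{\br{B}{C}} = \br{\br{A}{B}}{C} + (-1)^{|A||B|} \br{B}{\br{A}{C}}. $$
For $A$ of odd degree, let $\Delta_A = \br{A^*}{A} = A^*A + AA^*$.

Given a metric $\omega$, let $L$ be exterior multiplication by $\omega$, and let $\Lambda = L^*$. The operator $H = \br{L}{\Lambda}$ acts on $k$-forms as $k-n$, so that $\br{H}{A} = |A| A$. We put
$$ \lambda = \br{\del}{L} = \del\omega \w (\cdot), \qquad \tau = \br{\Lambda}{\lambda}, \qquad P = \del + \tau. $$
The operators $\lambda$ and $\tau$ involve no derivatives, and have bidegrees $(2,1)$ and $(1,0)$.

\begin{prop}[Demailly~\cite{De86}] \label{prop:demailly}
On any Hermitian manifold,
\begin{equation} \label{eq:demailly}
\br{\delbar^*}{L} = iP, \qquad \br{\Lambda}{\delbar} = -iP^*, \qquad \br{\Lambda}{\del} = i(\delbar^* + \ol{\tau}^*).
\end{equation}
\end{prop}

%%%%%%
\subsection{Pluriclosed threefolds}
%%%%%%

For real $(1,1)$-forms we use two equivalence relations:
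\begin{align*}
\chi' \sim \chi & \quad \text{if } \chi' - \chi = \ddb u \text{ for a real function } u, \\
\chi' \approx \chi & \quad \text{if } \chi' - \chi = \delbar\eta + \del\ol{\eta} \text{ for some } \eta \in \cA^{1,0}.
\end{align*}
The first implies the second, with $\eta = -\frac{i}{2}\del u$. Closed forms modulo $\sim$ make up the finite-dimensional Bott--Chern group $H^{1,1}_{BC}(M,\R)$. The class of a $\del\delbar$-closed form modulo $\approx$ is its \emph{Aeppli class}.

By a \emph{curve} or a \emph{surface} in $M$ we mean an irreducible closed analytic subset of dimension $1$ or $2$. Let $Y \subseteq M$ be an irreducible analytic subset of dimension $m$, and let $\Phi \in \cA^{m-1,m-1}$. Stokes' theorem gives
$$ \int_Y \chi' \w \Phi = \int_Y \chi \w \Phi \qquad \text{if $\chi' \approx \chi$ and $d\Phi = 0$, \ or if $\chi' \sim \chi$ and $\del\delbar\Phi = 0$.} $$
We use this constantly and without comment. For instance, if $\chi' \sim \chi$ are $\del\delbar$-closed and $Y$ is a surface, then $\int_Y \chi'^2 = \int_Y \chi^2$. Integrals with no indicated domain are over $M$.

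\begin{lemma} \label{lem:taming}
Let $n=3$, let $\Omega$ be a closed real $2$-form, and let $\chi$ be a metric with $\chi \approx \Omega^{1,1}$. Then $\chi$ is pluriclosed. If $Y$ is a curve, a surface, or $M$, and $m = \dim Y$, then
$$ \int_Y \Omega^m \geq \int_Y \chi^m > 0. $$
\end{lemma}
\begin{proof}
After adding an exact form $d(\eta + \ol\eta)$, we have $\Omega = \beta + \chi + \ol\beta$ with $\beta \in \cA^{2,0}$. Then $\del\chi = -\delbar\beta$, so $\del\delbar\chi = 0$. Moreover $(\Omega^2)^{2,2} = \chi^2 + 2\beta\w\ol\beta$ and $\Omega^3 = \chi^3 + 6\chi\w\beta\w\ol\beta$, and $\beta\w\ol\beta$ is nonnegative on every complex $2$-plane.
\end{proof}

A \emph{Gauduchon form} is a positive definite $\del\delbar$-closed $(n-1,n-1)$-form.

\begin{prop}[Gauduchon~\cite{Gauduchon}] \label{prop:gauduchon}
Let $\omega$ be a metric and $n \geq 2$. There is a unique function $h > 0$ with $\del\delbar(h\omega^{n-1}) = 0$ and $\int h\omega^n = 1$. A real top degree form $\mu$ equals $\ddb u \w \omega^{n-1}$ for some real function $u$ if and only if $\int h\mu = 0$.
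\end{prop}

The \emph{degree} of a $(1,1)$-form $\gamma$ is $\deg_\omega \gamma = \int \gamma \w h\omega^{n-1}$. For real $\gamma$, it is invariant under $\sim$, and there is $\gamma' \sim \gamma$ with $\gamma' \w \omega^{n-1} = (\deg_\omega\gamma)\,\omega^n$. Thus $\deg_\omega\gamma > 0$ if and only if some $\gamma' \sim \gamma$ has positive $\omega$-trace everywhere, which is an open condition on $\omega$.

Now let $\omega$ be a pluriclosed metric on a threefold. The symmetric bilinear form
$$ q(\gamma, \gamma') = \int \gamma \w \gamma' \w \omega $$
is well defined on $H^{1,1}_{BC}(M,\R)$, and it depends only on the Aeppli class of $\omega$. It behaves like the intersection form of a surface.

\begin{lemma} \label{lem:index}
Let $\omega$ be a pluriclosed metric on a threefold, and let $\gamma$ be a closed real $(1,1)$-form.
\begin{enumerate}[(a)]
\item If $\deg_\omega\gamma = 0$, then $q(\gamma,\gamma) \leq 0$, with equality only if $\gamma \sim 0$.
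\item If $q(\gamma,\gamma) \geq 0$ and $\deg_\omega\gamma > 0$, then $\deg_{\omega'}\gamma > 0$ for every metric $\omega' \approx \omega$.
\item If $q(\gamma,\gamma) \geq 0$ and $\deg_\omega\gamma > 0$, then only finitely many surfaces $S$ satisfy $\int_S \gamma\w\omega < 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), there is a primitive form $\gamma' \sim \gamma$, and $\gamma'^2 \w \omega = -\frac{1}{6}|\gamma'|^2\omega^3$. In (b), we have $\gamma \not\sim 0$, so by (a) the degree of $\gamma$ never vanishes along the segment from $\omega$ to $\omega'$. Each sign is an open condition, so the sign is constant.

For (c), note first that
\begin{equation} \label{eq:cone}
q(\gamma',\gamma') \geq 0 \ \text{ and } \ \deg_\omega\gamma' > 0 \quad \Longrightarrow \quad q(\gamma,\gamma') \geq 0.
\end{equation}
Indeed, $\gamma - c\gamma'$ has degree zero for some $c>0$, and then (a) gives $2c\,q(\gamma,\gamma') \geq q(\gamma,\gamma) + c^2 q(\gamma',\gamma')$.

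By the Poincar\'e--Lelong formula, each surface $S$ has a class in $H^{1,1}_{BC}(M,\R)$, with $\deg_\omega S = \int_S h\omega^2 > 0$ and $q(S,\gamma) = \int_S \gamma\w\omega$. If $S' \neq S$ is another surface, then the same formula on a resolution of $S$ shows that $q(S,S')$ is the integral of $\omega$ over an effective divisor, so $q(S,S') \geq 0$. Suppose that infinitely many surfaces have $q(S,\gamma) < 0$. A linear relation between their classes reads $D = D'$, where $D$ and $D'$ are nonnegative combinations of them without common components. Both are nonzero, by degree. Then $q(D,D) = q(D,D') \geq 0$ while $q(D,\gamma) < 0$, contradicting~\eqref{eq:cone}.
\end{proof}

%%%%%%
\subsection{Currents and the Monge--Amp\`ere equation}
%%%%%%

Call a real $(1,1)$-form $\chi$ \emph{big} if $\chi + \ddb\psi \geq g$ as currents, for some real distribution $\psi$ and some metric $g$. None of the next three results requires $\chi$ to be closed.

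\begin{prop}[Lamari {\cite[Lemme 3.3]{Lamari}}] \label{prop:lamari}
Let $\chi$ be a real $(1,1)$-form with $\int \chi\w G \geq 0$ for every Gauduchon form $G$. Then $\chi + \ddb\psi \geq 0$ for some real distribution $\psi$.
\end{prop}

\begin{prop}[Demailly~\cite{De92}, see also {\cite[Theorem 3.2]{DP}}] \label{prop:regularization}
If $\chi$ is big, then there are a metric $g$ on $M$, a proper analytic subset $E$, and a smooth function $\psi$ on $M \setminus E$ tending to $-\infty$ along $E$, such that $\chi + \ddb\psi \geq g$ on $M \setminus E$.
\end{prop}

\begin{prop}[Tosatti--Weinkove~\cite{TW}] \label{prop:TW}
Let $\chi$ be a metric and $\mu$ a positive volume form. For exactly one constant $c>0$, there is a metric $\chi' \sim \chi$ with $\chi'^n = c\mu$.
\end{prop}

We denote this constant by $c(\chi,\mu)$. It makes sense for every $\chi$ which is $\sim$-equivalent to a metric.

\begin{lemma} \label{lem:constant}
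If a metric $\chi_1 \sim \chi$ satisfies $\chi_1^n \geq c_1\mu$, then $c(\chi,\mu) \geq c_1$. The function $c(\chi,\mu)$ is continuous in $\mu$ for the uniform topology, and $c(\chi,\mu)^{1/n}$ is concave in $\chi$.
\end{lemma}
\begin{proof}
Write the solution as $\chi' = \chi_1 + \ddb u$. At a minimum of $u$ we have $\chi' \geq \chi_1$, which proves the first claim. It follows that $c(\chi,\mu') \geq c(\chi,\mu)/K$ whenever $\mu' \leq K\mu$, and this gives continuity. Concavity follows from the first claim and the concavity of $\det^{1/n}$ on positive Hermitian matrices.
\end{proof}

%%%%%%%%%%%%
\section{Pluriclosed identities} \label{sec:id}
%%%%%%%%%%%%

On a K\"ahler manifold, the equality $\Delta_\del = \Delta_{\delbar}$ can be read as $(\del + \del^*)^2 = \Delta_{\delbar}$. We show in Theorem~\ref{thm:id} that this survives on a pluriclosed manifold of any dimension, once the two operators are replaced by
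$$ \cD = P + P^*, \qquad Q = \delbar - i\lambda. $$
The commutators which we need are collected in the next lemma.

\begin{lemma} \label{lem:commutators}
Let $\omega$ be a pluriclosed metric. Then
\begin{align}
\br{P}{L} & = -2\lambda, & \br{\Lambda}{P^*} & = -2\lambda^*, & \br{\Lambda}{P + \del} & = 2i\delbar^*, \label{eq:com-1} \\
\br{P}{\delbar^*} & = 0, & \br{P + \del}{\delbar} & = i\br{P^*}{\lambda}. \label{eq:com-2}
\end{align}
\end{lemma}
\begin{proof}
Since $\br{L}{\lambda} = 0$, the Jacobi identity gives $\br{L}{\tau} = \br{H}{\lambda} = 3\lambda$. Hence $\br{P}{L} = \lambda - 3\lambda$, and the second equation in~\eqref{eq:com-1} is the adjoint of the first. Next, by~\eqref{eq:demailly},
$$ \br{L}{P^*} = i\br{L}{\br{\Lambda}{\delbar}} = i\br{H}{\delbar} + i\br{\Lambda}{\br{L}{\delbar}} = i\delbar - i\ol\tau. $$
Taking adjoints gives $\br{\Lambda}{P} = i(\delbar^* - \ol\tau^*)$. Adding the last equation of~\eqref{eq:demailly} completes~\eqref{eq:com-1}.

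Applying $\br{\Lambda}{\cdot\,}$ to $\br{\delbar}{\delbar} = 0$ gives $\br{P^*}{\delbar} = 0$, whose adjoint is the first equation in~\eqref{eq:com-2}. The pluriclosed condition says that $\br{\delbar}{\lambda} = 0$. Applying $\br{\Lambda}{\cdot\,}$ to it gives $\br{\delbar}{\tau} = i\br{P^*}{\lambda}$. This is the second equation in~\eqref{eq:com-2}, because $\br{\del}{\delbar} = 0$.
\end{proof}

\begin{thm}[Pluriclosed identities] \label{thm:id}
Let $\omega$ be a pluriclosed metric. Then
$$ \cD = \del + i\br{\Lambda}{Q}, \qquad \cD^2 = \Delta_Q. $$
\end{thm}
\begin{proof}
The first identity holds because $i\br{\Lambda}{Q} = P^* + \tau$. For the second, apply $\br{\Lambda}{\cdot\,}$ to the last equation of~\eqref{eq:com-2}. By~\eqref{eq:demailly} and~\eqref{eq:com-1}, the result is
$$ 2i\Delta_{\delbar} - i\br{P+\del}{P^*} = -2i\Delta_\lambda + i\br{P^*}{\tau}. $$
As $P + \del + \tau = 2P$, this says that
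\begin{equation} \label{eq:diagonal}
\Delta_P = \Delta_{\delbar} + \Delta_\lambda.
\end{equation}
For the terms which change the bidegree, we compute
$$ 2P^2 = -i\br{P}{\br{\delbar^*}{L}} = -i\br{\br{P}{\delbar^*}}{L} + i\br{\delbar^*}{\br{P}{L}} = -2i\br{\delbar^*}{\lambda}. $$
Combining this equation and its adjoint with~\eqref{eq:diagonal}, we get
\[ \cD^2 = \Delta_{\delbar} + \Delta_\lambda - i\br{\delbar^*}{\lambda} + i\br{\lambda^*}{\delbar} = \br{\delbar^* + i\lambda^*}{\delbar - i\lambda} = \Delta_Q. \qedhere \]
\end{proof}

\begin{rmk}
We do not claim Theorem~\ref{thm:id} as new. Equation~\eqref{eq:diagonal} is Demailly's Bochner--Kodaira--Nakano formula~\cite{De86} for a pluriclosed metric, and the full identity has counterparts in the language of spinors~\cite{Bismut} and of generalized geometry~\cite{Cavalcanti}. Our derivation follows the pattern of~\cite[Sections 4 and 5]{AKMM}, with $\Delta_Q$ absorbing the cross terms as $\Delta_{\del - \delbar}$ does there.
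\end{rmk}

%%%%%%%%%%%%
\section{Consequences of the pluriclosed identities} \label{sec:consequences}
%%%%%%%%%%%%

Let $\cK^{\mathrm{ev}}$ and $\cK^{\mathrm{odd}}$ be the kernels of $Q$ on $\bigoplus_{p \text{ even}} \cA^{p,0}$ and on $\bigoplus_{p \text{ odd}} \cA^{p,0}$. The equation $Qs=0$ is overdetermined, but Theorem~\ref{thm:id} makes it equivalent to an elliptic equation whose index is known.

\begin{prop} \label{prop:euler}
Let $\omega$ be a pluriclosed metric. Then the elements of $\cK^{\mathrm{ev}}$ and $\cK^{\mathrm{odd}}$ are $\del$-closed, and
$$ \dim\cK^{\mathrm{ev}} - \dim\cK^{\mathrm{odd}} = \sum_{p=0}^n (-1)^p h^{0,p}. $$
\end{prop}
\begin{proof}
The formally self-adjoint operator $\cD$ preserves $\cA^{\bu,0}$, on which both $Q^*$ and $\Lambda$ vanish. For $s \in \cA^{\bu,0}$, Theorem~\ref{thm:id} thus gives $\|\cD s\|^2 = \|Qs\|^2$ and $\del s = \cD s - i\Lambda Qs$. Hence $\ker\cD = \ker Q \subseteq \ker\del$ on $\cA^{\bu,0}$. Finally, $\cD$ differs from the elliptic operator $\del + \del^*$ by a term of order zero, so the two have the same index from even to odd forms. The index of $\del + \del^*$ is the Euler characteristic of $(\cA^{\bu,0},\del)$, which is the conjugate of the Dolbeault complex $(\cA^{0,\bu},\delbar)$.
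\end{proof}

From now on $n=3$. Consider the following condition on $M$:
\begin{equation} \label{eq:star}
\text{if $u \in \cA^{1,0}$ and $\del\delbar u = 0$, then $d(u - \del f) = 0$ for some complex function $f$.} \tag{$\star$}
\end{equation}
Pluriharmonic functions on $M$ are constant, so the natural map $H^{1,0}_{BC}(M) \to H^{1,0}_A(M)$ from Bott--Chern to Aeppli cohomology is injective. Condition~\eqref{eq:star} says that it is onto, that is, $h^{1,0}_{BC} = h^{1,0}_A$.

\begin{prop} \label{prop:closed}
Let $\omega$ be a pluriclosed metric on a threefold satisfying~\eqref{eq:star}. Then there is a closed real $(1,1)$-form $\alpha \approx \omega$.
\end{prop}
\begin{proof}
Let $H^{p,0}$ be the space of holomorphic $p$-forms, and let $H^{p,0}_\del$ be the cohomology of $(\cA^{\bu,0},\del)$, which has dimension $h^{0,p}$. We draw three conclusions from~\eqref{eq:star}.

First, if $u \in H^{1,0}$, then the function $f$ in~\eqref{eq:star} is pluriharmonic, so $du = 0$. Second, the resulting injection $H^{1,0} \to H^{1,0}_\del$ is onto, so $h^{1,0} = h^{0,1}$. Third, $H^{2,0} \subseteq \cK^{\mathrm{ev}}$ consists of closed forms, and the map
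\begin{equation} \label{eq:20}
H^{2,0} \longrightarrow H^{2,0}_\del
\end{equation}
is injective. Indeed, if $\del u$ is holomorphic, then $\del\delbar u = 0$, and~\eqref{eq:star} forces $\del u = 0$.

The space $\cK^{\mathrm{ev}}$ consists of the sums $a + \beta$, with $a$ constant and $\beta \in \cA^{2,0}$, for which $\delbar\beta = ia\,\del\omega$. Therefore $\dim\cK^{\mathrm{ev}} = h^{2,0} + e$, where $e=1$ if $\del\omega$ is $\delbar$-exact, and $e=0$ otherwise. The space $\cK^{\mathrm{odd}}$ consists of the sums $\phi + \Psi$, with $\phi \in H^{1,0}$ and $\Psi \in \cA^{3,0}$, for which $\delbar\Psi = i\,\del\omega\w\phi$. Therefore $\dim\cK^{\mathrm{odd}} = h^{3,0} + h^{1,0} - r$, where $r$ is the rank of
\begin{equation} \label{eq:rank}
H^{1,0} \longrightarrow H^{3,1}_{\delbar}(M), \qquad \phi \longmapsto [\del\omega\w\phi].
\end{equation}
We have $h^{1,0} = h^{0,1}$, and $h^{3,0} = h^{0,3}$ by Serre duality. Thus Proposition~\ref{prop:euler} reads
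\begin{equation} \label{eq:count}
e + r = 1 + h^{0,2} - h^{2,0}.
\end{equation}

For $\phi \in H^{1,0}$ and $\sigma \in H^{2,0}$ we have $\int \del\omega\w\phi\w\ol\sigma = \int d(\omega\w\phi\w\ol\sigma) = 0$. The forms $\ol\sigma$ span a subspace of $H^{0,2}_{\delbar}(M)$ of dimension $h^{2,0}$, since~\eqref{eq:20} is injective. Under Serre duality the image of~\eqref{eq:rank} annihilates this subspace, so $r \leq h^{0,2} - h^{2,0}$. By~\eqref{eq:count}, we must have $e=1$.

Hence $\del\omega = \delbar\beta$ for some $\beta \in \cA^{2,0}$, and $\del\beta = 0$ because $1 + i\beta \in \cK^{\mathrm{ev}}$. Now $\del\omega\w\phi = \delbar(\beta\w\phi)$, so $r=0$, and~\eqref{eq:count} shows that~\eqref{eq:20} is an isomorphism. We can thus write $\beta = \sigma + \del\eta$ with $\sigma$ holomorphic. Then $\del\omega = -\del\delbar\eta$, and the real form $\alpha = \omega + \delbar\eta + \del\ol\eta$ satisfies $\del\alpha = 0$.
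\end{proof}

When~\eqref{eq:star} fails we also obtain a closed form, of a different kind. The argument is essentially the one by which Chiose--R\u{a}sdeaconu~\cite{CR} bound $h^{0,1}_A - h^{0,1}_{BC}$ on astheno-K\"ahler manifolds.

\begin{prop} \label{prop:defect}
Let $\omega$ be a pluriclosed metric on a threefold which does not satisfy~\eqref{eq:star}. Then there is a closed real $(1,1)$-form $\gamma \approx 0$ with $q(\gamma,\gamma) \geq 0$ and $\deg_\omega\gamma > 0$.
\end{prop}
\begin{proof}
Let $u$ violate~\eqref{eq:star}. The forms $\zeta = \delbar u$ and $\sigma = \del u$ are closed. Multiplying $u$ by a unit complex number, we may assume that $\deg_\omega\zeta$ is real and nonnegative. Write $\zeta = \gamma + i\gamma'$ with $\gamma,\gamma'$ real, so that $\gamma = \frac12(\delbar u + \del\ol u) \approx 0$ and $\deg_\omega\gamma' = 0$. Integrating $\del\delbar(u\w\ol u) = \zeta\w\ol\zeta - \sigma\w\ol\sigma$ against $\omega$ gives
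$$ q(\gamma,\gamma) + q(\gamma',\gamma') = \int \sigma\w\ol\sigma\w\omega \geq 0. $$
By Lemma~\ref{lem:index}(a) we have $q(\gamma',\gamma') \leq 0$, so $q(\gamma,\gamma) \geq 0$. If $\deg_\omega\gamma$ were zero, the same lemma would give $\gamma \sim 0$, $\gamma' \sim 0$, and $\sigma = 0$. Then $\zeta = \delbar\del f$ for some $f$, and $d(u - \del f) = 0$, contrary to the choice of $u$.
\end{proof}

%%%%%%%%%%%%
\section{Positivity on pluriclosed threefolds} \label{sec:positivity}
%%%%%%%%%%%%

We now study how far a pluriclosed metric can be moved in the direction of a closed form of positive degree. This will be applied to the forms given by Propositions~\ref{prop:closed} and~\ref{prop:defect}.

%%%%%%
\subsection{Positivity near subvarieties}
%%%%%%

For each irreducible analytic subset $Y \subseteq M$, fix a resolution $\widetilde Y \to Y$ which is an isomorphism over the regular locus.

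\begin{defn}
A real $(1,1)$-form $\chi$ on $M$ is \emph{big on $Y$} if its pullback to $\widetilde Y$ is big. It is \emph{positive near} a closed subset $Z$ if some $\chi' \sim \chi$ is positive definite on $T_xM$ for all $x \in Z$.
\end{defn}

The next two lemmas are the arguments of Buchdahl and Lamari~\cite{Bu99, Bu00, Lamari} and of Demailly--P\u{a}un~\cite[Section 3]{DP}, respectively. We give the proofs, because our forms are not closed.

\begin{lemma} \label{lem:low}
Let $\omega$ be a pluriclosed metric, $\gamma$ a $\del\delbar$-closed real $(1,1)$-form, and $T>0$. Let $Y$ be a curve or a surface with $\int_Y (\omega + t\gamma)^{\dim Y} > 0$ for all $t \in [0,T]$. Then $\omega + T\gamma$ is big on $Y$.
\end{lemma}
\begin{proof}
On a compact Riemann surface, a form with positive integral is $\sim$-equivalent to a metric. So let $Y$ be a surface, and work on $\widetilde Y$. If $G$ is a Gauduchon form there, and $\chi$ is real and $\del\delbar$-closed with $\int_{\widetilde Y}\chi\w G = 0$, then Proposition~\ref{prop:gauduchon} gives a $G$-primitive $\chi' \sim \chi$. Hence $\int_{\widetilde Y}\chi^2 = \int_{\widetilde Y}\chi'^2 \leq 0$. It follows that $\int_{\widetilde Y}\chi\w G$ has constant sign along any path of $\del\delbar$-closed forms with positive square.

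Fix a Gauduchon form $G_0$. For small $\varepsilon>0$, the broken line from $\omega$ through $\omega + T\gamma$ to $\omega + T\gamma - \varepsilon G_0$ is such a path. Since $\int_{\widetilde Y}\omega\w G > 0$, the endpoint pairs positively with every $G$. Now apply Proposition~\ref{prop:lamari}.
\end{proof}

\begin{lemma} \label{lem:patch}
Let $Z \subseteq M$ be an analytic subset, possibly all of $M$. If a real $(1,1)$-form $\chi$ is big on every irreducible analytic subset of $Z$ of positive dimension, then $\chi$ is positive near $Z$.
\end{lemma}
\begin{proof}
It suffices to find a potential on a neighbourhood of $Z$, since it can then be cut off. We use induction on $m = \dim Z$, the case $m \leq 0$ being clear. Let $Y_1,\dots,Y_k$ be the $m$-dimensional components of $Z$, and let $Z_0$ be the union of the other components and the singular locus of $Z$.

Proposition~\ref{prop:regularization} gives a function $\psi_j$ on $\widetilde Y_j$, with analytic polar set $E_j$, such that $\chi + \ddb\psi_j$ dominates a metric. We can arrange that $E_j$ contains the preimage of $Z_0$. Indeed, this preimage is empty if $m=3$, and otherwise it is a finite union of divisors and points. We add to $\psi_j$ small multiples of $\log|s|^2$, for sections $s$ defining these divisors, and of cut-offs of $\log|z|^2$ centred at these points.

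Let $Z'$ be the union of $Z_0$ and the images of the $E_j$. It is analytic, of dimension less than $m$. The $\psi_j$ define a smooth function on the closed submanifold $Z \setminus Z'$ of $M \setminus Z'$, which tends to $-\infty$ along $Z'$. Extend it smoothly to $M \setminus Z'$, and add a locally finite sum $\sum_a C_a\rho_a|w_a|^2$. Here the $w_a$ are local holomorphic coordinates normal to $Z \setminus Z'$, the $\rho_a$ form a partition of unity along it, and the constants $C_a$ are large. We obtain a smooth function $\Psi$ on $M \setminus Z'$ with $\chi + \ddb\Psi > 0$ at all points of $Z \setminus Z'$.

By induction, there are a smooth function $\phi$ on $M$ and an open set $U \supseteq Z'$ with $\chi + \ddb\phi > 0$ on $\ol U$. After subtracting a constant from $\phi$, we have $\Psi > \phi + 2$ on the compact set $Z \cap \del U$. If $U_1 \Subset U$ is a small enough neighbourhood of $Z'$, then $\Psi < \phi - 2$ on $Z \cap \del U_1$. Let $\widetilde\max$ be a regularized maximum, which equals the maximum when its arguments differ by more than $1$. The function equal to $\phi$ on $U_1$, to $\widetilde\max(\phi,\Psi)$ on $U \setminus U_1$, and to $\Psi$ outside $U$ is smooth near $Z$, and it is the required potential.
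\end{proof}

Within an Aeppli class, a metric can be changed freely along a divisor at a bounded cost in volume.

\begin{lemma} \label{lem:surgery}
Let $\omega$ be a metric, $G$ a Gauduchon form, and $D$ a finite union of surfaces. Suppose that $\omega_1 \approx \omega$ is positive definite at all points of $D$. Then there is a metric $\omega' \approx \omega$, equal to $\omega_1$ near $D$, such that
$$ \int \omega'^3 \geq \frac{1}{16}\int\omega^3, \qquad \int \omega'\w G \leq 2\int\omega\w G. $$
\end{lemma}
\begin{proof}
Write $\omega_1 = \omega + \delbar\eta + \del\ol\eta$. Choose $b \in (0,1)$ and a neighbourhood $U$ of $D$ such that $\omega_1 \geq b\omega$ on $U$ and $\int_{M\setminus U}\omega^3 \geq \frac12\int\omega^3$. Let $\ell = \log|s|^2$, where $s$ is the canonical section of $\mathcal O(D)$ and the norm is any smooth Hermitian one. Off $D$ we have $\ddb\ell = -\Theta$, with $\Theta$ smooth on $M$.

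Fix a smooth $\rho \colon \R \to [0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Let $\kappa$ vanish on $(-\infty,-2]$ and satisfy $\kappa'' = (\rho')^2$, so that $\kappa'$ is bounded. For $A, N > 0$, put $\rho_N = \rho(\ell/N)$ and
$$ \omega' = \omega + \delbar(\rho_N\eta) + \del(\rho_N\ol\eta) + A\,\ddb\big(\kappa(\ell/N)\big). $$
Then $\omega'$ is smooth, $\omega' \approx \omega$, and $\omega' = \omega_1$ near $D$. Expanding and completing the square,
\begin{align*}
\omega' & = (1-\rho_N)\omega + \rho_N\omega_1 + \delbar\rho_N\w\eta + \del\rho_N\w\ol\eta + A\,i\del\rho_N\w\delbar\rho_N - \tfrac{A}{N}\kappa'(\ell/N)\Theta \\
& \geq (1-\rho_N)\omega + \rho_N\omega_1 - \tfrac1A\, i\eta\w\ol\eta - \tfrac{A}{N}\kappa'(\ell/N)\Theta.
\end{align*}
Choose $A$ so that $\frac1A i\eta\w\ol\eta \leq \frac b4\omega$. For large $N$, the function $\rho_N$ is supported in $U$ and $\frac AN\kappa'(\ell/N)\Theta \leq \frac b4\omega$. Then $\omega' \geq \frac b2\omega$ on $M$ and $\omega' \geq \frac12\omega$ outside $U$, which gives the first inequality. The second also holds for large $N$, because $\int(\omega'-\omega)\w G = 2\operatorname{Re}\int\rho_N\,\eta\w\delbar G$ tends to zero.
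\end{proof}

%%%%%%
\subsection{A continuity argument}
%%%%%%

Let $\omega$ be a pluriclosed metric, with $h$ as in Proposition~\ref{prop:gauduchon}, and let $\gamma$ be a closed real $(1,1)$-form with $\deg_\omega\gamma > 0$. We associate to the pair $(\omega,\gamma)$ the polynomial
$$ p(t) = \frac{3\deg_\omega\gamma}{\max h}\,t + 3t^2\int\gamma^2\w\omega + t^3\int\gamma^3 $$
and the set $I = \{t \in \R : \omega + t\gamma \text{ is $\sim$-equivalent to a metric}\}$, which is an open interval containing $0$. The following estimate replaces the cohomological invariance of the volume.

\begin{prop} \label{prop:estimate}
There is a constant $C>0$, depending only on $\omega$ and $\gamma$, with the following property. Suppose that $0 < t \in I$ and that $p>0$ on $(0,t]$. Then
\begin{enumerate}[(a)]
\item for every top degree form $\nu \geq 0$ with $\int\nu < p(t)$, there is a metric $\chi \sim \omega + t\gamma$ with $\chi^3 \geq \omega^3 + \nu$, and
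\item for every Gauduchon form $G$,
\begin{equation} \label{eq:estimate}
\int(\omega + t\gamma)\w G \geq \frac{p(t)}{C(1+t^2)}\int\omega\w G.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We claim that for $s \in (0,t]$ and any top degree form $\nu' \geq 0$,
\begin{equation} \label{eq:barrier}
c(\omega + s\gamma,\ \omega^3 + \nu') = 1 \quad \Longrightarrow \quad \int\nu' \geq p(s).
\end{equation}
Indeed, let $\chi \sim \omega + s\gamma$ be a metric with $\chi^3 = \omega^3 + \nu'$, and set $\xi = \chi - \omega \sim s\gamma$. The eigenvalues of $\chi$ with respect to $\omega$ have product at least $1$, so their sum is at least $3$. That is, $\xi\w\omega^2 \geq 0$ pointwise. Therefore
$$ (\max h)\int\xi\w\omega^2 \geq \int\xi\w h\omega^2 = s\deg_\omega\gamma. $$
Since $\gamma$ is closed and $\omega$ is pluriclosed, we have $\int\xi^2\w\omega = s^2\int\gamma^2\w\omega$ and $\int\xi^3 = s^3\int\gamma^3$. Hence
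$$ \int\nu' = \int(\chi^3 - \omega^3) = 3\int\xi\w\omega^2 + 3\int\xi^2\w\omega + \int\xi^3 \geq p(s), $$
as claimed.

By Lemma~\ref{lem:constant}, the function $s \mapsto c(\omega + s\gamma,\omega^3)^{1/3}$ is concave on $I$, hence continuous. Choose $\gamma' \sim \gamma$ with positive $\omega$-trace. For small $s>0$, the metric $\omega + s\gamma'$ satisfies $(\omega + s\gamma')^3 > \omega^3$, so $c(\omega + s\gamma,\omega^3) > 1$ by the same lemma. By~\eqref{eq:barrier} the value $1$ is not attained on $(0,t]$, so $c(\omega + t\gamma,\omega^3) > 1$. Likewise, the continuous function $r \mapsto c(\omega + t\gamma,\omega^3 + r\nu)$ does not attain the value $1$ on $[0,1]$. It therefore exceeds $1$ at $r=1$, which proves (a).

We deduce (b) by the Cauchy--Schwarz argument of Chiose~\cite{Ch16} and Popovici~\cite{Popovici}. Normalize $G$ so that $\int\omega\w G = 1$, and apply (a) with $\nu = \frac12p(t)\,\omega\w G$. Wedging $\omega \leq (\operatorname{tr}_\chi\omega)\chi$ with $G$, and using $\operatorname{tr}_\chi\omega = 3\chi^2\w\omega/\chi^3$, we obtain the inequality of products of volume forms
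$$ (\chi\w G)\,(\chi^2\w\omega) \geq \tfrac13\,\chi^3\,(\omega\w G) \geq \tfrac16\,p(t)\,(\omega\w G)^2. $$
Taking square roots and integrating gives
$$ \Big(\int\chi\w G\Big)\Big(\int\chi^2\w\omega\Big) \geq \tfrac16\,p(t). $$
The first factor is $\int(\omega + t\gamma)\w G$. With $\xi = \chi - \omega$, the second is
$$ \int\xi^2\w\omega + 2\int\chi\w\omega^2 - \int\omega^3 \leq t^2\int\gamma^2\w\omega + \frac{2(1 + t\deg_\omega\gamma)}{\min h}. $$
This is at most a constant times $1+t^2$, and~\eqref{eq:estimate} follows.
\end{proof}

\begin{cor} \label{cor:continuation}
Let $T>0$. Suppose that $p>0$ on $(0,T]$, and that $\int_Y(\omega + t\gamma)^{\dim Y} > 0$ for all curves and surfaces $Y$ and all $t \in [0,T]$. Then $T \in I$, and there is a metric $\chi \sim \omega + T\gamma$ with $\chi^3 \geq \omega^3$.
\end{cor}
\begin{proof}
Suppose that $t_0 = \sup I \leq T$. Inequality~\eqref{eq:estimate} holds for $0<t<t_0$, and so also for $t = t_0$. By Proposition~\ref{prop:lamari}, the form $\omega + t_0\gamma$ is big on $M$. It is big on all curves and surfaces by Lemma~\ref{lem:low}. Lemma~\ref{lem:patch} with $Z=M$ now gives $t_0 \in I$, which is impossible since $I$ is open. Thus $T \in I$, and Proposition~\ref{prop:estimate}(a) with $\nu = 0$ provides $\chi$.
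\end{proof}

In two of our three applications, the hypothesis on surfaces may fail for the given metric. We restore it with Lemma~\ref{lem:surgery}.

\begin{prop} \label{prop:push}
Let $\omega$ be a pluriclosed metric and let $k \in \{0,1\}$. Let $\gamma \approx -k\omega$ be a closed real $(1,1)$-form with
$$ \deg_\omega\gamma > 0, \qquad q(\gamma,\gamma) \geq 0, \qquad \int_S\gamma^2 \geq 0 \ \text{ for all surfaces } S. $$
Let $T>0$ satisfy $kT<1$, and let $G$ be a Gauduchon form. Then there is a metric $\chi \approx (1-kT)\omega$ with
$$ \int\chi^3 \geq \frac1{16}\int\omega^3, \qquad \deg_\omega\chi \geq T\deg_\omega\gamma, \qquad \int\chi\w G \leq \int(2\omega + T\gamma)\w G. $$
\end{prop}
\begin{proof}
Put $a = 1-kT > 0$. Let $D$ be the union of the surfaces $S$ with $\int_S\gamma\w\omega < 0$, of which there are finitely many by Lemma~\ref{lem:index}(c). For such a surface and any $s \geq 0$,
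\begin{equation} \label{eq:bad}
\int_S(a\omega - s\gamma)^2 = a^2\int_S\omega^2 - 2as\int_S\gamma\w\omega + s^2\int_S\gamma^2 > 0.
\end{equation}
For every curve $Y$ we have $\int_Y(a\omega - s\gamma) = (a+ks)\int_Y\omega > 0$. By Lemmas~\ref{lem:low} and~\ref{lem:patch}, some $\omega_1 \sim a\omega - T\gamma$ is positive definite at all points of $D$. Note that $\omega_1 \approx (a + kT)\omega = \omega$. Let $\omega' \approx \omega$ be the pluriclosed metric given by Lemma~\ref{lem:surgery}. (If $D$ is empty, take $\omega' = \omega$.)

We check the hypotheses of Corollary~\ref{cor:continuation} for the pair $(\omega',\gamma)$. Lemma~\ref{lem:index}(b) gives $\deg_{\omega'}\gamma > 0$. Let $t \in [0,T]$. Since $\int\gamma^3 = -k\,q(\gamma,\gamma)$, the terms of $p(t)$ of degree two and three add up to $t^2(3-kt)\,q(\gamma,\gamma) \geq 0$, so $p>0$ on $(0,T]$. For a curve $Y$ we have $\int_Y(\omega' + t\gamma) = (1-kt)\int_Y\omega > 0$. For a surface $S \subseteq D$, equation~\eqref{eq:bad} gives
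$$ \int_S(\omega' + t\gamma)^2 = \int_S(\omega_1 + t\gamma)^2 = \int_S\big(a\omega - (T-t)\gamma\big)^2 > 0. $$
For any other surface $S$,
$$ \int_S(\omega' + t\gamma)^2 = \int_S\omega'^2 + 2t\int_S\gamma\w\omega + t^2\int_S\gamma^2 > 0. $$
Hence there is a metric $\chi \sim \omega' + T\gamma \approx a\omega$ with $\chi^3 \geq \omega'^3$. The three inequalities follow from Lemma~\ref{lem:surgery} and from $\deg_\omega\omega' > 0$.
\end{proof}

%%%%%%%%%%%%
\section{The K\"ahler criterion} \label{sec:criterion}
%%%%%%%%%%%%

Combining the closed forms of Section~\ref{sec:consequences} with the results of Section~\ref{sec:positivity}, we arrive at our main theorem.

\begin{thm} \label{thm:main}
Let $M$ be a compact connected complex threefold admitting a pluriclosed metric. The following are equivalent:
\begin{enumerate}[(a)]
\item $M$ admits a K\"ahler metric,
\item $M$ is Hermitian-symplectic,
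\item $M$ admits a balanced metric,
\item $M$ has no nonzero closed positive $(1,1)$-current of the form $\delbar\eta + \del\ol\eta$, with $\eta$ a $(1,0)$-current,
\item $M$ satisfies~\eqref{eq:star}, that is, $h^{1,0}_{BC}(M) = h^{1,0}_A(M)$.
\end{enumerate}
When these hold, the Aeppli class of every pluriclosed metric contains a K\"ahler form.
\end{thm}
\begin{proof}
Clearly (a) implies (b) and (c). Pairing a current with the square of a balanced metric shows that (c) implies (d). We prove that each of (b) and (d) implies (e), and then that (e) implies the last assertion, and hence (a).

\emph{Step 1: if (e) fails, then so do (d) and (b).} Let $\omega$ be any pluriclosed metric, and let $\gamma \approx 0$ be the closed form given by Proposition~\ref{prop:defect}. We have $\int_S\gamma^2 = 0$ for all surfaces $S$, so Proposition~\ref{prop:push} applies with $k=0$ and arbitrary $T>0$.

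Its last inequality gives $\int(2\omega + T\gamma)\w G > 0$ for all $T$, so $\int\gamma\w G \geq 0$ for every Gauduchon form $G$. By Proposition~\ref{prop:lamari} there is a closed positive current $\gamma + \ddb\psi$. It has the form $\delbar\eta + \del\ol\eta$, and it is nonzero because its degree is positive. Thus (d) fails.

Now suppose that $\Omega$ is a closed real $2$-form with positive definite $(1,1)$-part, and make the choice $\omega = \Omega^{1,1}$. For each $T$ we have a metric $\chi \approx \omega$ with $\deg_\omega\chi \geq T\deg_\omega\gamma$. Applying Lemma~\ref{lem:taming} to $2\Omega$ and $\chi + \omega$, we find
$$ T\deg_\omega\gamma \leq (\max h)\int\chi\w\omega^2 \leq (\max h)\int(\chi + \omega)^3 \leq 8(\max h)\int\Omega^3. $$
This is false for large $T$, so (b) fails.

\emph{Step 2: a closed form of positive degree.} Assume (e), and let $\omega$ be any pluriclosed metric. Proposition~\ref{prop:closed} gives a closed real $(1,1)$-form $\alpha \approx \omega$. By Lemma~\ref{lem:taming}, for all curves $Y$ and surfaces $S$,
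\begin{equation} \label{eq:numbers}
\int_Y\alpha = \int_Y\omega > 0, \qquad \int_S\alpha\w\omega = \int_S\alpha^2 > 0, \qquad V := q(\alpha,\alpha) = \int\alpha^3 > 0.
\end{equation}
Lemma~\ref{lem:index}(a) shows that $\deg_\omega\alpha \neq 0$. Suppose that $\deg_\omega\alpha < 0$. Then Proposition~\ref{prop:push} applies to $\gamma = -\alpha$, with $k=1$ and any $T \in (0,1)$. It gives a metric $\chi \approx (1-T)\alpha$, and by Lemma~\ref{lem:taming},
$$ \frac1{16}\int\omega^3 \leq \int\chi^3 \leq (1-T)^3V. $$
This is false for $T$ close to $1$. Therefore $\deg_\omega\alpha > 0$.

\emph{Step 3: the class of $\alpha$ is K\"ahler.} For the pair $(\omega,\alpha)$ we have $p(t) \geq t^3V$ for all $t>0$. By~\eqref{eq:numbers}, every nonzero combination $s\omega + t\alpha$ with $s,t \geq 0$ satisfies
\begin{equation} \label{eq:combination}
\int_Y(s\omega + t\alpha)^{\dim Y} > 0 \qquad \text{for all curves and surfaces } Y.
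\end{equation}
Corollary~\ref{cor:continuation} then shows that $I$ contains $[0,\infty)$, so~\eqref{eq:estimate} holds for all $t>0$. Dividing it by $t$ and letting $t \to \infty$, we obtain
$$ \int\alpha\w G \geq \frac VC\int\omega\w G $$
for every Gauduchon form $G$. By Proposition~\ref{prop:lamari}, the form $\alpha$ is big on $M$. It is big on every curve and surface, by~\eqref{eq:combination} and Lemma~\ref{lem:low} with $\gamma = \alpha - \omega$ and $T=1$. Lemma~\ref{lem:patch} with $Z=M$ now gives a metric $\alpha' \sim \alpha$. This metric is closed, and $\alpha' \approx \omega$.
\end{proof}

\begin{cor} \label{cor:conjectures}
Let $M$ be a compact complex threefold.
\begin{enumerate}[(a)]
\item If the complex structure is tamed by a symplectic form $\Omega$, then $M$ is K\"ahler. Moreover, $\Omega$ is cohomologous to the sum of a K\"ahler form and the real part of a holomorphic $2$-form.
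\item If $M$ admits a pluriclosed metric and a balanced metric, then $M$ is K\"ahler.
\item If $M$ admits a pluriclosed metric and satisfies the $\del\delbar$-lemma, then $M$ is K\"ahler.
\end{enumerate}
\end{cor}
\begin{proof}
In (a), the metric $\Omega^{1,1}$ is pluriclosed, so the theorem gives a K\"ahler form $\alpha = \Omega^{1,1} + \delbar\eta + \del\ol\eta$. Then $\Omega + d(\eta + \ol\eta) = \alpha + \sigma + \ol\sigma$ with $\sigma \in \cA^{2,0}$, and $d\sigma = 0$ by bidegree. Part (b) is contained in the theorem. For (c), the $\del\delbar$-lemma makes Bott--Chern and Aeppli cohomology isomorphic, so~\eqref{eq:star} holds.
\end{proof}

\begin{rmk}
Twistor spaces of compact anti-self-dual $4$-manifolds are balanced, and manifolds in the Fujiki class satisfy the $\del\delbar$-lemma. Thus Corollary~\ref{cor:conjectures} contains the theorem of Verbitsky~\cite{Ve14} quoted in the introduction, as well as the three-dimensional case of the theorem of Chiose~\cite{Ch14}.
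\end{rmk}

%%%%%%%%%%%%
\section{Summary and discussion} \label{sec:conclusion}
%%%%%%%%%%%%

Every compact complex surface has a pluriclosed metric, and for surfaces condition~\eqref{eq:star} is equivalent to $b_1$ being even. Theorem~\ref{thm:main} therefore shows that the K\"ahler criterion for surfaces persists in dimension three, provided that a pluriclosed metric exists. It can no longer be phrased in terms of $b_1$: the Calabi--Eckmann threefold $S^3 \times S^3$ is pluriclosed and simply connected, but not K\"ahler.

We have not proved either conjecture in dimension four or higher. Theorem~\ref{thm:id} and Proposition~\ref{prop:euler} hold in all dimensions, but the assumption $n=3$ is essential afterwards. In Proposition~\ref{prop:closed}, it leaves so few terms in the Euler characteristic that a single index computation decides whether $\del\omega$ is $\delbar$-exact. In Lemma~\ref{lem:index} and Proposition~\ref{prop:estimate}, it makes $\omega^{n-2}$ a $\del\delbar$-closed form. As a result, the linear term is the only nonconstant term of $\int(\omega + \xi)^3$ which is not cohomological, and that term is controlled by the inequality of arithmetic and geometric means. Simply assuming $\del\delbar\omega^{n-2} = 0$ in higher dimensions is not enough, since there are non-K\"ahler manifolds carrying both such a metric and a balanced one. (See~\cite{FGV, LU}.)

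We end with some questions suggested by the proof.
\begin{itemize}
\item Can Theorem~\ref{thm:id}, applied in all bidegrees, be used to show that the Aeppli class of a Hermitian-symplectic metric contains a closed $(1,1)$-form in every dimension?
\item On a non-K\"ahler pluriclosed threefold, what can be said about the rank and the singularities of the closed positive current produced by Theorem~\ref{thm:main}? When does it come from a holomorphic foliation or a divisor?
\end{itemize}

\end{document}
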